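\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{On Riesz bases of reproducing kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every model space $K_\Theta=H^2\ominus\Theta H^2$ has a Riesz basis of normalized reproducing kernels, which answers a question of Nikolski. The Riesz bounds are absolute constants, and the points may be taken from any prescribed, sufficiently fine hyperbolic net. The proof rests on the construction of a Muckenhoupt weight adapted to $\Theta$; the selector theorem of Bownik and Londner is used to separate the points.
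\end{abstract}

\maketitle

\section{Introduction}

Let $H^2$ be the Hardy space of the unit disc $\DD$, let $m$ be normalized Lebesgue measure on $\TT=\partial\DD$, and let $k_w(z)=(1-\bar wz)^{-1}$ be the Cauchy kernel.

\begin{defn}
A family $\{u_i\}$ in a Hilbert space is a \emph{Riesz sequence} with bounds $0<c_1\le c_2$ if all finite sums obey
\[
c_1\sum|a_i|^2\le\Big\|\sum a_iu_i\Big\|^2\le c_2\sum|a_i|^2 .
\]
It is a \emph{Bessel sequence} with bound $c_2$ if the second inequality holds. A complete Riesz sequence is a \emph{Riesz basis}.
\end{defn}

\begin{defn}
The \emph{model space} of a nonconstant inner function $\Theta$ is $K_\Theta=H^2\ominus\Theta H^2$. Its reproducing kernels, and their normalizations, are
\[
k^\Theta_w(z)=\frac{1-\overline{\Theta(w)}\Theta(z)}{1-\bar wz},\qquad
\widehat k^\Theta_w=\frac{k^\Theta_w}{\norm{k^\Theta_w}},\qquad w\in\DD .
\]
\end{defn}

Systems of such kernels generalize exponential systems on an interval, which correspond to an inner function with a single point mass. To describe what is known about them, put
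\[
b_w(z)=\frac{z-w}{1-\bar wz},\qquad d(z,w)=\operatorname{artanh}|b_w(z)|,
\]
so that $d$ is the hyperbolic metric. The \emph{Carleson constant} of a family $Z\subset\DD$, repetitions allowed, is
\[
[Z]=\sup_{z\in\DD}\sum_{w\in Z}\big(1-|b_w(z)|^2\big).
\]
A set $W$ is \emph{interpolating} if it is separated in the metric $d$ and $[W]<\infty$. In $H^2$ itself one has the theorem of Carleson and Shapiro--Shields.

\begin{thm}[\cite{SS,Gar}]\label{t:SS}
If $W$ is interpolating, then $\{k_w/\norm{k_w}\}_{w\in W}$ is a Riesz sequence in $H^2$. Its bounds depend only on $[W]$ and on the separation of $W$.
\end{thm}

For model spaces the basic criterion is due to Hru\v{s}\v{c}\"ev, Nikolski and Pavlov.

\begin{thm}[\cite{HNP}]\label{t:HNP}
Suppose that $\sup_{w\in W}|\Theta(w)|<1$. Then $\{\widehat k^\Theta_w\}_{w\in W}$ is a Riesz basis of $K_\Theta$ if and only if $W$ is interpolating and the Toeplitz operator with symbol $\Theta\overline{B_W}$ is invertible, where $B_W$ is the Blaschke product of $W$.
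\end{thm}

The criterion does not tell whether a suitable $W$ exists. This leads to the question of Nikolski, see \cite{Nik,Bar}:

\emph{Does every model space have a Riesz basis of normalized reproducing kernels?}

There are two classical sources of such bases. If a Frostman shift $(\Theta-a)/(1-\bar a\Theta)$ is an interpolating Blaschke product, its zeros will do. If one of the Clark measures of $\Theta$ is purely atomic, there is an orthonormal basis of boundary kernels \cite{Cla}. Further bases are obtained from these by perturbation \cite{Bar}. Neither source is available for the inner functions of \cite{AAN}, whose hyperbolic derivative tends to zero at the boundary.

By Theorem \ref{t:HNP}, a positive answer would follow if every inner function were a uniform limit of interpolating Blaschke products, as asked by Garnett and Jones. It is known that inner functions can be approximated by quotients of such products \cite{Jon}, and in modulus by the products themselves \cite{HN}; see also \cite{NS}. These results do not give an invertible Toeplitz operator, and we know of no earlier construction of a basis that applies to all $\Theta$.

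The last steps of our proof resemble the scheme by which Bownik and Londner obtained syndetic Riesz sequences of exponentials: arrange a Bessel family in blocks, keep one element of each block, and pass from finite systems to infinite ones by a diagonal argument. Their selector theorem \cite[Theorems 2.1 and 3.6]{BL} rests on the solution of the Kadison--Singer problem \cite{MSS}. We state its finite version for unit vectors.

\begin{thm}[\cite{BL}]\label{t:BL}
There are absolute constants $C_0,\eps_0>0$ with the following property. Let $\{u_i\}_{i\in I}$ be a finite Bessel sequence of unit vectors with bound $N$, and let $J_1,\dots,J_n\subset I$ be disjoint sets with at least $C_0N$ elements each. Then one can pick $i_k\in J_k$, $1\le k\le n$, so that $\{u_{i_k}\}_{k=1}^n$ is a Riesz sequence with lower bound $\eps_0$.
\end{thm}

\section{Results}\label{S2}

Call $X\subset\DD$ a \emph{$\kappa$-net} if it has no accumulation point in $\DD$ and every point of $\DD$ lies within hyperbolic distance $\kappa$ of a point of $X$. Our main result says that one net contains a basis for every model space.

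\begin{thm}\label{A}
There are absolute constants $\kappa,c_1,c_2>0$ such that the following holds. For every $\kappa$-net $X$ and every nonconstant inner function $\Theta$ there is an interpolating set $W\subset X$ for which $\{\widehat k^\Theta_w\}_{w\in W}$ is a Riesz basis of $K_\Theta$ with bounds $c_1,c_2$.
\end{thm}

\begin{rem*}
We do not claim that $\sup_W|\Theta|<1$. The basis may therefore lie outside the range of Theorem \ref{t:HNP}, and we do not settle the stronger form of Nikolski's question that asks for an invertible Toeplitz operator, nor the problem of Garnett and Jones.
\end{rem*}

Since $K_\Theta$ is the complement of $\Theta H^2$, the Gram matrix of $\{k^\Theta_w\}_{w\in W}$ depends only on the values of $\Theta$ on $W$. We use this in the following form. Throughout the paper,
\[
M=\frac{1+\Theta}{1-\Theta},\qquad\text{so that}\qquad 1-|\Theta|^2=\frac{4\re M}{|1+M|^2}.
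\]

\begin{lem}\label{l:gram}
Let $\mu$ be a finite positive measure on $\TT$, let $y\in\mathbb R$, and put $A(z)=iy+\int\frac{\zeta+z}{\zeta-z}\,d\mu(\zeta)$. If $A=M$ on a set $W\subset\DD$, then the assignment
\[
k^\Theta_w\longmapsto\big(1-\overline{\Theta(w)}\big)k_w,\qquad w\in W,
\]
extends to a linear isometry of the span of these kernels into $L^2(\mu)$.
\end{lem}

\begin{proof}
For all $z,w\in\DD$, direct computation gives
\[
\langle k^\Theta_w,k^\Theta_z\rangle=\big(1-\overline{\Theta(w)}\big)\big(1-\Theta(z)\big)\frac{M(z)+\overline{M(w)}}{2(1-\bar wz)},
\qquad
\langle k_w,k_z\rangle_{L^2(\mu)}=\frac{A(z)+\overline{A(w)}}{2(1-\bar wz)} .\qedhere
\]
\end{proof}

Theorem \ref{A} thus has a formulation in terms of measures.

\begin{cor}\label{c:meas}
For every singular probability measure $\sigma$ on $\TT$ there is an interpolating set $W$ such that the normalized Cauchy kernels at the points of $W$ form a Riesz basis of $L^2(\sigma)$ with bounds $c_1,c_2$.
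\end{cor}

\begin{proof}
Let $\Theta$ be the inner function for which $M$ is the Herglotz integral of $\sigma$. Lemma \ref{l:gram}, applied on all of $\DD$, gives an isometry $K_\Theta\to L^2(\sigma)$. It is onto, because the Cauchy kernels are complete in $L^2(\sigma)$ by the F.~and M.~Riesz theorem. Now use Theorem \ref{A}.
\end{proof}

\begin{cor}
Every cyclic unitary operator with singular spectral measure has a rank one perturbation that is similar to a diagonal operator.
\end{cor}

\begin{proof}
Realize the operator $U$ as multiplication by $\zeta$ in $L^2(\sigma)$ and take $W$ from Corollary \ref{c:meas}. The formula $Tk_w=\bar wk_w$, $w\in W$, defines an operator similar to a diagonal one. Since $U^*k_w=\bar\zeta+\bar wk_w$, the operator $U^*-T$ has rank one. Take adjoints.
\end{proof}

Section \ref{S3} treats a finite Blaschke product of degree $n$. Frostman shifts amount to solving the equation $M=A$ with a constant $A$. We let $A$ vary, keeping $\re A$ a Muckenhoupt weight, and arrange that the $n$ solutions have an absolute Carleson constant. Around each solution we place a block of points of $X$, and Theorem \ref{t:BL} picks one point per block. Lemma \ref{l:gram} then shows that the chosen kernels form a Riesz sequence. There are exactly $n=\dim K_\Theta$ of them, so they form a basis. In Section \ref{S4} we pass to the limit.

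\section{The Riesz basis bound - finite Blaschke products}\label{S3}

The goal of this section is a finite dimensional version of Theorem \ref{A}. The estimate \eqref{e:tight} is what will keep the points from escaping to the circle in the limit. The letters $c,C$ denote positive absolute constants that may change from line to line.

\begin{thm}\label{t:fin}
There are absolute constants $\kappa,\beta,c_1,c_2,C>0$ such that the following holds. For every $\kappa$-net $X$ and every Blaschke product $\Theta$ of finite degree $n\ge1$ there is a $\beta$-separated set $W\subset X$ with $[W]\le C$ such that $\{\widehat k^\Theta_w\}_{w\in W}$ is a Riesz basis of $K_\Theta$ with bounds $c_1,c_2$, and
\begin{equation}\label{e:tight}
\sum_{w\in W}\frac{1-|w|^2}{(1-|\Theta(w)|^2)^2}\le C .
\end{equation}
\end{thm}

\subsection{Carleson families and weights}
We use the following standard facts \cite{Gar}. For every arc $I\subset\TT$ of length $|I|$ and all $G\in H^p$, $p\geq1$,
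\begin{equation}\label{e:carl}
\sum_{\substack{w\in Z,\ w/|w|\in I\\ 1-|w|\le|I|}}(1-|w|)\le C[Z]\,|I|,
\qquad
\sum_{w\in Z}(1-|w|^2)|G(w)|^p\le C[Z]\norm{G}_p^p .
\end{equation}
Also, $1-|b_w(z)|^2=\cosh^{-2}d(z,w)$. Hence moving $z$, or each of the points $w$, by a distance at most $R$ changes the sum that defines $[Z]$ by a factor at most $e^{2R}$.

Write $P[f]$ for the Poisson integral, $P_+$ for the Riesz projection, and $\norm f_*=\norm f_{L^1(m)}+\norm f_{\mathrm{BMO}}$. The next lemma is classical. Its use together with Lemma \ref{l:gram} is close to Sarason's comparison of de Branges--Rovnyak spaces with weighted Hardy spaces \cite{Sar}.

\begin{lem}\label{l:weight}
There is an absolute $\eps_1>0$ with the following property. Let $v$ be positive and continuous on $\TT$ with $\norm{\log v}_*\le\eps_1$, and let $h$ be outer with $|h|^2=v$ on $\TT$. Then
\begin{enumerate}
\item[(i)] $|h|^2\le P[v]\le C|h|^2$ in $\DD$;
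\item[(ii)] $\int(v^8+v^{-8})\,dm\le C$;
\item[(iii)] $\norm{P_+(\bar hx)}_2\le\norm x_{L^2(v\,dm)}\le C\norm{P_+(\bar hx)}_2$ for all $x\in H^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $f=\log v$. The John--Nirenberg inequality and the conformal invariance of BMO \cite[Chapter VI]{Gar} give, for small $\eps_1$,
\[
P\big[\exp\big(8|f-P[f](z)|\big)\big](z)\le C,\qquad z\in\DD .
\]
As $|h|^2=\exp P[f]$, this and Jensen's inequality yield (i) and (ii), and also $P[v]P[1/v]\le C$. So $1/v$ is an $A_2$ weight, and $P_+$ has norm at most $C$ on $L^2(dm/v)$ by \cite{HMW}. The first inequality in (iii) is clear. For the second, put $y=P_+(vx)/h\in H^2$. Then $\norm y_2\le C\norm x_{L^2(v\,dm)}$ and
\[
\norm x^2_{L^2(v\,dm)}=\langle x,hy\rangle=\langle P_+(\bar hx),y\rangle .\qedhere
\]
\end{proof}

To bound a Carleson constant it is enough to find one good point in every hyperbolic disc of a fixed radius. This principle is known for Blaschke products, see \cite{GM}. We need the following estimate.

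\begin{lem}\label{l:jensen}
Let $M$ and $A$ be analytic in $\DD$ with positive real parts, and suppose that $F=M-A$ has a finite family of zeros $Z$, counted with multiplicity. If $F(z)\ne0$, then
\[
\sum_{w\in Z}\big(1-|b_w(z)|^2\big)\le2\log\Big(8+\frac{8\re A(z)}{|F(z)|}\Big).
\]
\end{lem}

\begin{proof}
Let $y=\im A(z)$. A number $\xi$ with positive real part satisfies $|\xi|^{1/2}\le\sqrt2\re\xi^{1/2}$. Thus $|F|^{1/2}$ has the harmonic majorant
\[
u=\sqrt2\re\big((M-iy)^{1/2}+(A-iy)^{1/2}\big),\qquad u(z)^2\le8\big(|F(z)|+\re A(z)\big).
\]
Let $B=\prod_{w\in Z}b_w$. The function $|F/B|^{1/2}$ is subharmonic and $|B|\to1$ uniformly at $\TT$, so $|F/B|^{1/2}\le u$ in $\DD$. This bounds $1/|B(z)|$. It remains to use $1-x^2\le2\log(1/x)$ for $0<x\le1$.
\end{proof}

\subsection{An adapted weight}
We construct $A$ scale by scale, adding a small analytic bump wherever $M-A$ is too small on a whole disc. The use of local bumps to achieve nondegeneracy is in the spirit of Donaldson's transversality argument \cite{Don}. Here each bump creates a zero of $M-A$, so Lemma \ref{l:jensen} limits the number of bumps. Bumps of relative size $\eta$ will have Carleson constant $O(\log(1/\eta))$, and their total effect on the weight will therefore be small.

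\begin{prop}\label{p:weight}
There is an absolute constant $K$ with the following property. For every Blaschke product $\Theta$ of finite degree $n\geq1$ there is a function $A$, analytic near $\overline\DD$, with $v=\re A>0$ on $\overline\DD$, such that
\begin{enumerate}
\item[(i)] $\norm{\log v}_*\le\eps_1$ and $|\im A(0)|\le1$;
\item[(ii)] the zeros of $M-A$ in $\DD$, counted with multiplicity, form a family $Z$ of exactly $n$ points with $[Z]\le K$.
\end{enumerate}
\end{prop}

\begin{proof}
The construction depends on an integer $L\ge100$, fixed in Step 4, and on a small $\eta>0$, fixed in Step 6. The constants $c,C$ depend on neither of them.

\emph{Step 1: the bumps.} For $j\ge1$ let $s_j=L^{-2j}$, and let $\Lambda_j$ consist of $L^{2j-1}$ equally spaced points on the circle $|z|=1-s_j$. The angle between neighbors is $2\pi Ls_j$. For $\lambda\in\Lambda_j$ put
\[
t_\lambda(z)=\frac{s_j}{|1-\bar\lambda z|},\qquad
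\varphi_\lambda(z)=\frac{s_j^2\,b_\lambda(z)}{(1-\bar\lambda z)^2},\qquad
D_\lambda=\{z:|b_\lambda(z)|\le\tfrac12\}.
\]
On $\overline\DD$ we have $t_\lambda\le1$, $|\varphi_\lambda|\le t_\lambda^2$ and $|\varphi_\lambda'|\le4t_\lambda^3/s_j$. From the identity $1-\bar\lambda z=(1-|\lambda|^2)/(1+\bar\lambda b_\lambda(z))$ we get
\begin{equation}\label{e:disc}
t_\lambda(z)\ge\tfrac14,\qquad|z-\lambda|\le2s_j,\qquad1-|z|\ge s_j/6\qquad(z\in D_\lambda).
\end{equation}
In particular $|\varphi_\lambda|\ge1/32$ on $\partial D_\lambda$, and all the discs $D_\lambda$ are disjoint.

For $\mu\in\Lambda_i$ we have $|1-\bar\mu z|\ge c\,(s_i+1-|z|+|\arg\bar\mu z|)$. Summing over the equally spaced points gives
\begin{equation}\label{e:sum1}
\sum_{\mu\in\Lambda_i}t_\mu(z)^{3/2}\le C\Big(\frac{s_i}{s_i+1-|z|}\Big)^{1/2}\le C\qquad(z\in\overline\DD).
\end{equation}
If $z\in D_\lambda$ and $\mu$ is the $k$-th neighbor of $\lambda$ in $\Lambda_j$, then $t_\mu(z)\le C/(kL)$. Hence
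\begin{equation}\label{e:sum2}
\sum_{\mu\in\Lambda_j\setminus\{\lambda\}}t_\mu(z)^{3/2}\le\frac CL\qquad(\lambda\in\Lambda_j,\ z\in D_\lambda).
\end{equation}

\emph{Step 2: the recursion.} Let $A_0=1$. Suppose $A_{j-1}$ has been defined and $v_{j-1}=\re A_{j-1}$ is positive on $\overline\DD$. Call $\lambda\in\Lambda_j$ \emph{active} if
\[
\max_{D_\lambda}|M-A_{j-1}|\le\frac{\eta}{100}\,v_{j-1}(\lambda).
\]
Let $\Lambda_j^*$ be the set of active points, and define
\[
A_j=A_{j-1}+E_j,\qquad E_j=\eta\sum_{\lambda\in\Lambda_j^*}v_{j-1}(\lambda)\varphi_\lambda .
\]
Put $\tau=1/100$. We claim that if $\eta$ is below an absolute constant, then every $v_j$ is positive on $\overline\DD$ and $g_j=\log(v_j/v_{j-1})$ satisfies
\begin{equation}\label{e:ind}
|g_j|\le\tau,\qquad|\nabla g_j|\le\tau/s_j\qquad\text{on }\overline\DD .
\end{equation}

Assume this for all indices less than $j$. Let $\lambda\in\Lambda_j$, $z\in\overline\DD$ and $t=t_\lambda(z)$. Since $|z-\lambda|\le s_j/t$,
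\[
\Big|\log\frac{v_{j-1}(\lambda)}{v_{j-1}(z)}\Big|\le\tau\sum_{l\ge1}\min\Big(2,\frac{L^{-2l}}t\Big)\le2\tau\Big(1+\log\frac1t\Big).
\]
Therefore
\begin{equation}\label{e:growth}
\tfrac12\,t_\lambda(z)^{1/2}\le\frac{v_{j-1}(\lambda)}{v_{j-1}(z)}\le2\,t_\lambda(z)^{-1/2}.
\end{equation}
Together with the bounds on $\varphi_\lambda$ and \eqref{e:sum1}, this gives on $\overline\DD$
\begin{equation}\label{e:E}
\frac{|E_j|}{v_{j-1}}\le2\eta\sum_{\lambda\in\Lambda_j^*}t_\lambda^{3/2}\le C\eta,
\qquad
\frac{|E_j'|}{v_{j-1}}\le\frac{C\eta}{s_j}.
\end{equation}
For small $\eta$ the function $v_j/v_{j-1}=1+\re E_j/v_{j-1}$ is thus at least $1/2$. Using also $|\nabla\log v_{j-1}|\le\sum_{i<j}\tau/s_i\le1/s_j$, we obtain
\begin{equation}\label{e:g}
|g_j|\le4\eta\sum_{\lambda\in\Lambda_j^*}t_\lambda^{3/2}\le C\eta,\qquad|\nabla g_j|\le\frac{C\eta}{s_j}.
\end{equation}
For small $\eta$ this implies \eqref{e:ind} and closes the induction. We also take $\eta$ so small that $|E_j|\le v_{j-1}$.

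\emph{Step 3: the process stops.} By \eqref{e:ind} we have $e^{-\tau j}\le v_{j-1}\le e^{\tau j}$, and hence $|A_{j-1}|\le Ce^{\tau j}$. At an active point $\lambda\in\Lambda_j$ it follows that $\re M(\lambda)\ge e^{-\tau j}/2$ and $|M(\lambda)|\le Ce^{\tau j}$. Consequently
\[
ce^{-3\tau j}\le1-|\Theta(\lambda)|^2\le2\norm{\Theta'}_\infty L^{-2j},
\]
which is impossible for large $j$. So $A_j$ is eventually equal to a fixed function $A$, analytic near $\overline\DD$, with $v=\re A>0$ on $\overline\DD$.

The equation $M=A$ is equivalent, with multiplicities, to $\Theta=(A-1)/(A+1)$. The right side has modulus less than $1$ on $\TT$. By Rouch\'e's theorem, $F=M-A$ has exactly $n$ zeros in $\DD$. Moreover, \eqref{e:sum1} and \eqref{e:E} give $|E_j(0)|\le C\eta(2/L)^j$. Hence $|\im A(0)|\le1$ for small $\eta$.

\emph{Step 4: a good point in every disc.} Fix $\lambda\in\Lambda_j$ and write $\omega=v_{j-1}(\lambda)$. Let
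\[
R_\lambda=\begin{cases}A-A_{j-1}-\eta\omega\varphi_\lambda&\text{if $\lambda$ is active},\\ A-A_{j-1}&\text{otherwise.}\end{cases}
\]
On $D_\lambda$ we have $v_{i-1}\le4\cdot2^{i-j}\omega$ for all $i\ge j$, by \eqref{e:disc}, \eqref{e:growth} and \eqref{e:ind}. By \eqref{e:growth} and \eqref{e:sum2}, the other bumps of level $j$ contribute at most $C\eta\omega/L$ on $D_\lambda$. By \eqref{e:disc}, \eqref{e:sum1} and \eqref{e:E}, a level $i>j$ contributes at most $C\eta\omega(2/L)^{i-j}$. Thus $|R_\lambda|\le C\eta\omega/L$ on $D_\lambda$. We now fix $L$, an absolute constant, so that
\[
|R_\lambda|\le\frac{\eta\omega}{200}\qquad\text{on }D_\lambda .
\]

If $\lambda$ is not active, then $|F|\ge\eta\omega/200$ at some point of $D_\lambda$. If $\lambda$ is active, then on $\partial D_\lambda$
\[
|F+\eta\omega\varphi_\lambda|\le\frac{3\eta\omega}{200},\qquad|\eta\omega\varphi_\lambda|\ge\frac{\eta\omega}{32}.
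\]
In this case $|F|\ge\eta\omega/200$ on $\partial D_\lambda$, and $F$ has a zero in $D_\lambda$ by Rouch\'e's theorem. In both cases $v\le4\omega+2\eta\omega\le5\omega$ on $D_\lambda$. So every $D_\lambda$ contains a point $z_\lambda$ with
\begin{equation}\label{e:good}
|F(z_\lambda)|\ge\frac{\eta}{1000}\,v(z_\lambda).
\end{equation}

\emph{Step 5: Carleson constants.} Since $L$ has been fixed, every point of $\DD$ lies within an absolute hyperbolic distance of some $z_\lambda$. Lemma \ref{l:jensen} and \eqref{e:good} show that the zeros $Z$ of $F$ satisfy $[Z]\le C\log(1/\eta)$. Let $\Lambda^*=\bigcup_j\Lambda_j^*$. The discs $D_\lambda$, $\lambda\in\Lambda^*$, are disjoint and each contains a point of $Z$. Hence also
\[
[\Lambda^*]\le C\log(1/\eta).
\]

\emph{Step 6: the weight.} On $\TT$ we have $\log v=\sum_jg_j$. Fix an arc $I$. By \eqref{e:g}, the sum of the terms with $s_j\ge|I|$ oscillates on $I$ by at most $C\eta\sum_{s_j\ge|I|}|I|/s_j\le C\eta$. For the other terms, \eqref{e:g} gives
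\[
\int_I\sum_{s_j<|I|}|g_j|\,dm\le4\eta\sum_{\lambda\in\Lambda^*,\ 1-|\lambda|<|I|}\ \int_It_\lambda^{3/2}\,dm .
\]
Let $2^kI$ be the arc concentric with $I$ of length $\min(2^k|I|,2\pi)$. If $\lambda/|\lambda|\in2I$, the last integral is at most $C(1-|\lambda|)$. If $\lambda/|\lambda|\in2^{k+1}I\setminus2^kI$ with $k\ge1$, it is at most
\[
C|I|\Big(\frac{1-|\lambda|}{2^k|I|}\Big)^{3/2}\le C\,2^{-3k/2}(1-|\lambda|).
\]
By \eqref{e:carl}, the whole sum over $\lambda$ is at most $C[\Lambda^*]|I|\sum_{k\ge0}2^{-k/2}$. The case $I=\TT$ of this estimate also bounds the $L^1$ norm of $\log v$. Altogether,
\[
\norm{\log v}_*\le C\eta\log(1/\eta).
\]
Fix an absolute $\eta$ for which this is at most $\eps_1$ and the earlier smallness conditions hold. Then (i) holds, and (ii) follows from Steps 3 and 5.
\end{proof}

\subsection{Selecting the points}
Let $A$, $v$ and $Z=\{z_1,\dots,z_n\}$ be given by Proposition \ref{p:weight}, and let $h$ be outer with $|h|^2=v$ on $\TT$. The points $z_k$ may cluster or coincide, and they need not belong to $X$. We first show that they can be moved freely over a short distance. For the related fact about Blaschke products, see \cite{MS}.

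Put $N=\lceil3K\rceil$. Since $\cosh^{-2}1>1/3$, a closed hyperbolic disc of radius $1$ contains $z_k$ for at most $N$ indices $k$.

\begin{lem}\label{l:move}
There is an absolute $\delta\in(0,1/2)$ with the following property. If $w_1,\dots,w_n$ are distinct and $d(w_k,z_k)\le\delta$ for all $k$, then there is $e\in H^\infty$ with $\norm e_\infty\le1/2$ such that $A+h^2e=M$ at every $w_k$.
\end{lem}

\begin{proof}
We must interpolate $\Psi=(M-A)/h^2$ at the points $w_k$. Let $\eps=1/(2N)$, assume $\delta\le\eps/2$, and let $\Omega$ be the union of the open hyperbolic discs of radius $\eps$ centered at the $z_k$. A component of $\Omega$ contains $z_k$ for at most $N$ indices. Otherwise some $N+1$ of the discs would have a connected union, and their centers would lie within distance $2N\eps=1$ of one of them.

Let $z\in\partial\Omega$. Then $d(z,z_k)=\eps$ for some $k$, so $|b_{z_k}(z)|\le1/2$. We apply the Schwarz--Pick lemma to $M$ and to $A$, which agree at $z_k$, and then Harnack's inequality and Lemma \ref{l:weight}(i). This gives
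\[
|M(z)-A(z)|\le4v(z_k)\le12v(z)\le C|h(z)|^2 .
\]
Thus $|\Psi|\le C$ on $\partial\Omega$.

Let $B=\prod_kb_{w_k}$. For $z\in\partial\Omega$ we have $d(z,w_k)\ge\eps/2$ for all $k$, and so $\log(1/|b_{w_k}(z)|)\le C(1-|b_{w_k}(z)|^2)$. Summing over $k$, we find that $|B|\ge c$ on $\partial\Omega$.

For a component $U$ of $\Omega$ put
\[
Q_U=\prod_{k:\,z_k\in U}\frac{b_{w_k}}{b_{z_k}} .
\]
In $\DD$ we have $|b_{w_k}-b_{z_k}|\le2|w_k-z_k|/(1-|w_k|)\le C\delta$, while $|b_{z_k}|\ge c$ on $\partial\Omega$. There are at most $N$ factors, so $|1-Q_U|\le C\delta$ on $\partial U$. Since $\Psi$ vanishes on $Z$ with multiplicities, the function $\Psi Q_U/B$ is analytic near $\overline U$.

By the duality between $H^\infty/BH^\infty$ and $H^1$ \cite[Chapter IV]{Gar}, the least norm of an interpolant $e$ equals the supremum, over $G$ in the unit ball of $H^1$, of
\[
\Big|\sum_k\frac{\Psi(w_k)G(w_k)}{B'(w_k)}\Big|
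=\frac1{2\pi}\Big|\sum_U\int_{\partial U}\frac{\Psi\,(1-Q_U)\,G}{B}\,dz\Big|
\le C\delta\int_{\partial\Omega}|G|\,|dz| .
\]
The set $\partial\Omega$ lies in the union of the hyperbolic circles of radius $\eps$ around the $z_k$. Since $[Z]\le K$, arc length on these circles is a Carleson measure with an absolute constant. The last expression is therefore at most $C\delta$, and we choose $\delta$ so that $C\delta\le1/2$.
\end{proof}

The selector theorem now chooses the new points.

\begin{lem}\label{l:select}
There are absolute $\kappa,\beta>0$ such that every $\kappa$-net $X$ contains points $w_1,\dots,w_n$ with $d(w_k,z_k)\le\delta$ for all $k$ and $d(w_k,w_l)\ge\beta$ for $k\ne l$.
\end{lem}

\begin{proof}
Let $r=\lceil C_0N\rceil$ and $\kappa=\delta/(8r)$. On a geodesic ray from $z_k$, mark the points at distances $i\delta/(2r)$, $1\le i\le r$. Choose $x_{k,i}\in X$ within distance $\kappa$ of the $i$-th marked point. Then $d(x_{k,i},z_k)\le\delta$. For fixed $k$, the open hyperbolic discs $\Delta_{k,i}$ of radius $\kappa$ around the $x_{k,i}$ are disjoint.

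Let $\nu$ be hyperbolic area, and let $u_{k,i}\in L^2(\nu)$ be the normalized indicator function of $\Delta_{k,i}$. If $z\in\Delta_{k,i}$, then $d(z,z_k)\le1$. So each $z$ belongs to at most $N$ of the discs, and
\[
\sum_{k,i}|\langle f,u_{k,i}\rangle|^2\le\sum_{k,i}\int_{\Delta_{k,i}}|f|^2\,d\nu\le N\norm f^2,\qquad f\in L^2(\nu).
\]
Apply Theorem \ref{t:BL} to the blocks $J_k=\{(k,i):1\le i\le r\}$. It selects indices $i_k$ for which $\{u_{k,i_k}\}$ has lower Riesz bound $\eps_0$. Put $w_k=x_{k,i_k}$. For $k\ne l$ we get $\norm{u_{k,i_k}-u_{l,i_l}}^2\ge2\eps_0$. By M\"obius invariance the left side is a function of $d(w_k,w_l)$ alone, and it tends to zero with this distance. This gives $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:fin}]
Let $W=\{w_1,\dots,w_n\}$ be given by Lemma \ref{l:select}. It is $\beta$-separated and $[W]\le3K$. Let $\widetilde A=A+h^2e$, with $e$ from Lemma \ref{l:move}. Then $\widetilde A$ is bounded, $\widetilde A=M$ on $W$, and $\widetilde v=\re\widetilde A$ satisfies $v/2\le\widetilde v\le3v/2$ almost everywhere on $\TT$.

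Let $a_w$, $w\in W$, be scalars and put $x=\sum a_w(1-\overline{\Theta(w)})k_w$. We apply in turn Lemma \ref{l:gram} with $d\mu=\widetilde v\,dm$, Lemma \ref{l:weight}(iii), and Theorem \ref{t:SS}. Since $P_+(\bar hk_w)=\overline{h(w)}k_w$, this gives
\[
\Big\|\sum_{w\in W}a_wk^\Theta_w\Big\|^2=\norm x^2_{L^2(\widetilde v\,dm)}\asymp\norm{P_+(\bar hx)}_2^2
\asymp\sum_{w\in W}|a_w|^2\,\frac{|1-\Theta(w)|^2|h(w)|^2}{1-|w|^2}
\]
with absolute constants. The case of a single term shows that the last fraction is comparable to $\norm{k^\Theta_w}^2$. Hence $\{\widehat k^\Theta_w\}_{w\in W}$ is a Riesz sequence with absolute bounds. It has $n=\dim K_\Theta$ elements, so it is a Riesz basis.

It remains to check \eqref{e:tight}. In $\DD$ we have $\re\widetilde A\ge P[v]/2\ge|h|^2/2$. Thus for $w\in W$
\[
\frac1{1-|\Theta(w)|^2}=\frac{|1+\widetilde A(w)|^2}{4\re\widetilde A(w)}\le\Big|\frac{1+\widetilde A(w)}{h(w)}\Big|^2 .
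\]
By \eqref{e:carl} and the Cauchy--Schwarz inequality, the sum in \eqref{e:tight} is at most
\[
C\int|1+\widetilde A|^4v^{-2}\,dm\le C\,\|1+\widetilde A\|_8^4\Big(\int v^{-4}\,dm\Big)^{1/2}.
\]
The theorem of M.~Riesz on conjugate functions gives $\|\widetilde A\|_8\le C\norm v_8+|\im A(0)|$. Lemma \ref{l:weight}(ii) and Proposition \ref{p:weight}(i) finish the proof.
\end{proof}

\section{Arbitrary inner functions}\label{S4}

Let $\Theta$ be a nonconstant inner function. By Carath\'eodory's theorem \cite[Chapter I]{Gar} there are nonconstant finite Blaschke products $\Theta_n$ that converge to $\Theta$ locally uniformly. All these functions have norm $1$ in $H^2$, so $\Theta_n\to\Theta$ in $H^2$, and hence in $H^1$. Let $W_n\subset X$ be the set that Theorem \ref{t:fin} provides for $\Theta_n$.

Riesz inequalities pass to a limit easily, but completeness could be lost at the boundary. The next lemma rules this out.

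\begin{lem}\label{l:tail}
For $0<\rho<1$ let
\[
T_n(\rho)=\sum_{w\in W_n,\ |w|>\rho}\frac{1-|w|^2}{1-|\Theta_n(w)|^2}.
\]
Then $\lim_{\rho\to1}\limsup_{n\to\infty}T_n(\rho)=0$.
\end{lem}

\begin{proof}
For $x,\gamma>0$ we have $x^{-1}\le\gamma x^{-2}+\gamma^{-2}x$. Together with \eqref{e:tight}, this gives
\[
T_n(\rho)\le C\gamma+\gamma^{-2}\sum_{w\in W_n,\ |w|>\rho}(1-|w|^2)\big(1-|\Theta_n(w)|^2\big).
\]
For any $l$ we have $1-|\Theta_n|^2\le2|\Theta_n-\Theta_l|+1-|\Theta_l|^2$. Since $[W_n]\le C$, it follows from \eqref{e:carl} that
\[
\limsup_{n\to\infty}T_n(\rho)\le C\gamma+C\gamma^{-2}\Big(\norm{\Theta-\Theta_l}_1+\max_{\rho\le|z|\le1}\big(1-|\Theta_l(z)|^2\big)\Big).
\]
Let first $\rho\to1$, then $l\to\infty$, and finally $\gamma\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The net $X$ has finitely many points in each disc $|z|\le\rho<1$. By a diagonal argument, we may pass to a subsequence and find $W\subset X$ such that, for every $\rho<1$, the sets $W_n$ and $W$ agree in $|z|\le\rho$ for all large $n$. Then $W$ is $\beta$-separated and $[W]\le C$, so $W$ is interpolating.

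A finite subset of $W$ is contained in $W_n$ for large $n$, and the Gram matrices of the kernels $\widehat k^{\Theta_n}_w$ on this subset converge to that of the kernels $\widehat k^\Theta_w$. Therefore $\{\widehat k^\Theta_w\}_{w\in W}$ is a Riesz sequence with bounds $c_1,c_2$.

To prove completeness, consider a finite sum $f=\sum_la_lk^\Theta_{\xi_l}$ with $\xi_l\in\DD$, and put $f_n=\sum_la_lk^{\Theta_n}_{\xi_l}$. Then $f_n\to f$ pointwise, $\norm{f_n}\to\norm f$, and $|f_n|\le S$ in $\DD$, where $S=\sum_l2|a_l|/(1-|\xi_l|)$. A Riesz basis with lower bound $c_1$ is a frame with the same lower bound. Since $\|k^{\Theta_n}_w\|^2=(1-|\Theta_n(w)|^2)/(1-|w|^2)$, we obtain
\[
c_1\norm{f_n}^2\le\sum_{w\in W_n,\ |w|\le\rho}\frac{|f_n(w)|^2}{\|k^{\Theta_n}_w\|^2}+S^2\,T_n(\rho).
\]
Let $n\to\infty$ and then $\rho\to1$. By Lemma \ref{l:tail},
\[
c_1\norm f^2\le\sum_{w\in W}|\langle f,\widehat k^\Theta_w\rangle|^2 .
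\]
Such functions $f$ are dense in $K_\Theta$, and the right side is continuous in $f$ because the system is a Bessel sequence. So the inequality holds on all of $K_\Theta$, and the system is complete.
\end{proof}

We close with two questions that our method does not answer.

\textbf{Open problem 1.} Can $W$ always be chosen with $\sup_W|\Theta|<1$? By Theorem \ref{t:HNP} this is the Toeplitz form of Nikolski's question. Our construction gives only the averaged bound \eqref{e:tight}, because $A$ need not stay in a fixed compact subset of the right half-plane.

\textbf{Open problem 2.} Given $\eps>0$, does every model space have a Riesz basis of normalized reproducing kernels with bounds $1-\eps$ and $1+\eps$?

\end{document}
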